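\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}[theorem]

\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Epi}{Epi}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Iso}{Iso}
\newcommand{\N}{\mathbb N}
\newcommand{\LL}{\mathbb L}
\newcommand{\GG}{\mathbb G}
\newcommand{\vep}{\varepsilon}
\newcommand{\nrm}[1]{\|#1\|}

\begin{document}

\title{The Ramsey property for lattices and quasi-Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

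\begin{abstract}
We prove that finite lattices with linear extensions form a Ramsey class. This settles the partition problem for finite lattices, studied by Pr\"omel and Voigt and by Ne\v{s}et\v{r}il and R\"odl in the early 1980s: the Ramsey degree of a finite lattice is the number of isomorphism types of its linear extensions. It follows that the universal minimal flow of the automorphism group of the random lattice $\LL$ is the space of linear extensions of $\LL$. We also prove that the isometry group of the $p$-Gurarij space is extremely amenable for $0<p<1$.

We use a coding of embeddings by rigid surjections, similar to the one that Barto\v{s}ov\'a, L\'opez-Abad, Lupini and Mbombo used for Banach spaces. For lattices this coding preserves joins but not meets. The meets are then repaired in finitely many rounds, by embedding into powers of suitable amalgams.
\end{abstract}

\maketitle

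\section{Introduction}

Among the minimal continuous actions of a topological group $G$ on compact spaces there is a largest one, the \emph{universal minimal flow} of $G$. The group is \emph{extremely amenable} when this flow is a point. For automorphism groups of ultrahomogeneous structures, the Kechris--Pestov--Todorcevic (KPT) correspondence \cite{KPT} turns the computation of this flow into a Ramsey problem about finite substructures. Melleray and Tsankov \cite{MT} gave a version for metric structures, in which the Ramsey property is approximate.

Barto\v{s}ov\'a, L\'opez-Abad, Lupini and Mbombo \cite{BLLM} proved the approximate Ramsey property of finite-dimensional Banach spaces, and deduced that the isometry group of the Gurarij space is extremely amenable. They read an embedding into $\ell_\infty^n$ as a word whose letters are functionals, and they order the letters by their norms. After an enlargement of the target and a small perturbation, the dual of an embedding becomes a rigid surjection, and the Dual Ramsey Theorem of Graham and Rothschild \cite{GR} applies. The argument depends on the Hahn--Banach theorem, that is, on the injectivity of the scalar field. Here we treat two classes for which no such injective object is available: lattices, and $p$-normed spaces with $p<1$.

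The partition problem for lattices asks for which finite lattices $A$ the following holds: for all $r\in\N$ and every finite lattice $B$ there is a finite lattice $L$ such that, whenever the sublattices of $L$ isomorphic to $A$ are colored with $r$ colors, some sublattice isomorphic to $B$ sees only one color. More generally, one asks for the \emph{Ramsey degree} of $A$, the least $t$ such that one can always achieve at most $t$ colors. The subject goes back to Pr\"omel and Voigt \cite{PV} and to Ne\v{s}et\v{r}il and R\"odl \cite{NR84}; in the latter paper the property is proved for the one-element lattice.

The neighboring classes are well understood. Boolean algebras are covered by the Dual Ramsey Theorem. Posets with linear extensions form a Ramsey class \cite{NR84,PTW}. The result closest to ours is that of Soki\'c \cite{So}, who proved the same for semilattices, where embeddings preserve only one operation. For two operations there are negative results. Kechris and Soki\'c \cite{KS} showed that no expansion of the finite distributive lattices by linear orders is Ramsey, and Ma\v{s}ulovi\'c \cite{Ma19} obtained similar conclusions for other varieties. To the best of our knowledge, the problem for the class of all finite lattices has remained open, including the finiteness of the Ramsey degrees. The same goes for its dynamical form, which is to find the universal minimal flow of $\Aut(\LL)$. Here $\LL$ is the \emph{random lattice}, the Fra\"{\i}ss\'e limit of the finite lattices.

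Our main result, Theorem \ref{main}, is that finite lattices with linear extensions form a Ramsey class. Consequently the Ramsey degree of $A$ is the number of its linear extensions divided by $|\Aut(A)|$, and it equals one exactly when $A$ is an ordinal sum of antichains. The universal minimal flow of $\Aut(\LL)$ is the space of linear extensions of $\LL$. Our second result concerns the $p$-Gurarij space $\GG_p$ of Cabello S\'anchez, Garbuli\'nska-Wegrzyn and Kubi\'s \cite{CGK}. We prove the approximate Ramsey property of finite-dimensional $p$-normed spaces, and hence the extreme amenability of $\Iso(\GG_p)$, for all $0<p\le 1$. The case $p=1$ is the theorem of \cite{BLLM}.

The proof for lattices begins with a coding that resembles that of \cite{BLLM}. The dual operator corresponds to the upper adjoint of an embedding, and the ordering by norm corresponds to a linear extension. (For related uses of rigid surjections see \cite{Fo,Ma18,Sol}.) This gives a poset with a Ramsey family of copies of $B$ whose joins are right and whose meets are wrong, which is essentially Soki\'c's theorem. One cannot simply impose the missing inequalities, since each of them forces others and the process may collapse $B$. We use instead the partite construction of Ne\v{s}et\v{r}il and R\"odl \cite{NR89}. The ideas of iterating this construction, and of nesting it to make operations single-valued, are taken from Hubi\v{c}ka and Ne\v{s}et\v{r}il \cite{HN}. Their iteration removes obstructions of bounded size, whereas a collapse in a lattice may have an arbitrarily long derivation. The new point is to realize each step inside a power $S^N$ of an amalgam $S$, and to use the whole product order. Each failure of a meet then has a weight, bounded in advance, and every round raises the least weight of a failure.

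For $p$-normed spaces we adapt the perturbation step of \cite{BLLM}: we add to the target one block of coordinates for each embedding in a net, and perturb the embeddings until an exact partition theorem applies.

Section \ref{sec:lat} is about lattices. The main theorem is stated and reduced to three propositions in Subsection \ref{ss:systems}. These are proved in Subsections \ref{ss:joins}--\ref{ss:meets}, and the Ramsey degrees and the universal minimal flow are computed in Subsection \ref{ss:umf}. Section \ref{sec:p}, which can be read independently, is about $p$-Banach spaces.

\section{The Ramsey property of finite lattices}\label{sec:lat}

Lattices are nonempty, and a lattice embedding is an injective map preserving $\vee$ and $\wedge$. An \emph{ordered lattice} is a finite lattice together with a linear order $\preceq$ that extends the lattice order $\le$. For ordered lattices $A$ and $B$, let $\Emb(A,B)$ be the set of $\preceq$-increasing lattice embeddings of $A$ into $B$. This section is devoted to the following result and its consequences.

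\begin{theorem}\label{main}
For all ordered lattices $A,B$ and every $r\in\N$ there is an ordered lattice $L$ such that every $r$-coloring of $\Emb(A,L)$ is constant on $\beta\circ\Emb(A,B)$ for some $\beta\in\Emb(B,L)$.
\end{theorem}

We use three standard facts about finite posets. Subposets always carry the induced order.
\begin{enumerate}[(F1)]
\item Every finite poset is a subposet of a finite lattice, its Dedekind--MacNeille completion, in such a way that all existing suprema and infima are preserved.
\item Every linear extension of a subposet extends to a linear extension of the whole poset.
\item If two posets $X$ and $Y$ induce the same order on $X\cap Y$, then the transitive closure of the union of their orders is a partial order on $X\cup Y$, with $X$ and $Y$ as subposets. If $x\in X$ and $y\in Y$ are comparable, then some point of $X\cap Y$ lies weakly between them.
\end{enumerate}

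\subsection{Systems of copies}\label{ss:systems}

Until the end of Subsection \ref{ss:meets} we fix $A$, $B$ and $r$. We put $E=\Emb(A,B)$, and we may assume that $E\neq\emptyset$.

\begin{definition}
A \emph{system} is a finite poset $X$ together with a set of injective maps $\beta\colon B\to X$, called its \emph{$B$-copies}, such that $\beta(b\vee b')$ is the supremum in $X$ of $\beta(b)$ and $\beta(b')$ for all $b,b'\in B$. The \emph{$A$-copies} of $X$ are the maps $\beta\circ e$, where $\beta$ is a $B$-copy and $e\in E$. The system is \emph{Ramsey} if every $r$-coloring of its $A$-copies is constant on $\beta\circ E$ for some $B$-copy $\beta$.
\end{definition}

All copies are injective and preserve joins, so they are order embeddings. A \emph{morphism} of systems is a map $f\colon X\to Y$ such that $x<x'$ implies $f(x)<f(x')$, and such that $f\circ\beta$ is a $B$-copy of $Y$ for every $B$-copy $\beta$ of $X$. A \emph{system over} a system $C$ is a system with a distinguished morphism to $C$, always denoted by $\pi$. A \emph{morphism over $C$} is one that commutes with these projections. In a disjoint union of systems, points of different summands are incomparable.

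\begin{definition}
A \emph{meet triple} of $X$ is a triple $(\beta(b),\beta(b'),\beta(b\wedge b'))$, where $\beta$ is a $B$-copy and $b,b'\in B$. The system is \emph{functional} if the first two entries of a meet triple determine the third. A \emph{test} is a quadruple $(x,y,m,z)$, where $(x,y,m)$ is a meet triple and $z\le x,y$. The test \emph{holds} if $z\le m$, and it \emph{fails} otherwise.
\end{definition}

Morphisms send meet triples to meet triples, tests to tests, and tests that hold to tests that hold. If $\sigma$ is an $A$-copy, then $(\sigma(a),\sigma(a'),\sigma(a\wedge a'))$ is a meet triple. All tests hold exactly when the $B$-copies send meets to infima.

\begin{proposition}\label{p:joins}
There is a Ramsey system $C_0$ with a linear extension for which all $B$-copies are $\preceq$-increasing.
\end{proposition}

\begin{proposition}\label{p:functional}
Over every Ramsey system there is a functional Ramsey system.
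\end{proposition}

\begin{proposition}\label{p:meets}
Over every functional Ramsey system there is a Ramsey system in which all tests hold.
\end{proposition}

We first see how these statements give the theorem.

\begin{proof}[Proof of Theorem \ref{main}]
The three propositions give a Ramsey system $X$ over $C_0$ in which all tests hold. Order $X$ linearly according to the position of $\pi(x)$ in the linear extension of $C_0$, breaking ties arbitrarily. Since $\pi$ is a morphism, this is a linear extension of $X$ for which all $B$-copies are increasing. Let $L$ be the completion of $X$ from (F1), and extend the linear order to $L$ by (F2). Every $B$-copy of $X$ belongs to $\Emb(B,L)$. A coloring of $\Emb(A,L)$ therefore restricts to a coloring of the $A$-copies of $X$, and we conclude because $X$ is Ramsey.
\end{proof}

\subsection{Rigid surjections and joins}\label{ss:joins}

A surjection $\gamma\colon R\to R'$ between finite linear orders is \emph{rigid} if $s\mapsto\min\gamma^{-1}(s)$ is increasing. We write $\Epi(R,R')$ for the set of such maps, and we identify $n$ with $\{0,\dots,n-1\}$.

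\begin{theorem}[Dual Ramsey Theorem \cite{GR}]\label{DRT}
For all finite linear orders $R,R'$ and every $r\in\N$ there is $n$ such that every $r$-coloring of $\Epi(n,R)$ is constant on $\Epi(R',R)\circ\gamma$ for some $\gamma\in\Epi(n,R')$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{p:joins}]
Let $A_\bot$ and $B_\bot$ be obtained by adding a new element $\bot$, least in both orders. Extend each $e\in E$ by $e(\bot)=\bot$. Since $e$ preserves joins, there is a map $e^*\colon B_\bot\to A_\bot$ such that
\[
e(a)\le b\iff a\le e^*(b).
\]
We have $e^*(e(a))=a$. If $e^*(b)=a$, then $e(a)\le b$, and so $e(a)\preceq b$. Thus $e(a)$ is the $\preceq$-least preimage of $a$. As $e$ is increasing, $e^*\in\Epi(B_\bot,A_\bot)$.

Let $n$ be given by Theorem \ref{DRT} for $A_\bot$, $B_\bot$ and $r$. Let $C_0$ be the set of nonempty subsets of $n$, ordered by reverse inclusion. Its $B$-copies are the maps
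\[
\beta_\gamma(b)=\{i<n: b\le\gamma(i)\},\qquad \gamma\in\Epi(n,B_\bot).
\]
Clearly $\beta_\gamma(b\vee b')=\beta_\gamma(b)\cap\beta_\gamma(b')$. Since $\gamma$ is rigid and $\preceq$ extends $\le$, we have $\min\beta_\gamma(b)=\min\gamma^{-1}(b)$. Order the members of $C_0$ by their least elements, breaking ties by a linear extension of $C_0$. This is a linear extension of $C_0$, and each $\beta_\gamma$ is strictly increasing for it. In particular $\beta_\gamma$ is injective.

For $\delta\in\Epi(n,A_\bot)$ put $\alpha_\delta(a)=\{i<n:a\le\delta(i)\}$. Then $\beta_\gamma\circ e=\alpha_{e^*\circ\gamma}$. Given an $r$-coloring of the $A$-copies, give $\delta$ the color of $\alpha_\delta$ if this is an $A$-copy, and any color otherwise. Theorem \ref{DRT} provides $\gamma$ such that $\beta_\gamma\circ E$ is monochromatic.
\end{proof}

\subsection{Stars and their powers}\label{ss:stars}

Let $P$ and $Q$ be systems over $C$, and let $\mathcal A$ be a set of $A$-copies of $C$. We write $Q\to(P)^{\mathcal A}$ if for every $r$-coloring $c$ of the $A$-copies of $Q$ there is a morphism $g\colon P\to Q$ over $C$ such that $c(g\circ\sigma)=c(g\circ\tau)$ for all $A$-copies $\sigma,\tau$ of $P$ with $\pi\circ\sigma=\pi\circ\tau\in\mathcal A$. By composing morphisms we see that
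\begin{equation}\label{trans}
Q'\to(Q)^{\mathcal A'}\ \text{ and }\ Q\to(P)^{\mathcal A}\quad\text{imply}\quad Q'\to(P)^{\mathcal A\cup\mathcal A'}.
\end{equation}
Regard $B$ as a system whose only $B$-copy is the identity. Let $P_C$ be the disjoint union of such systems, one for each $B$-copy $\beta$ of $C$, with the summand of $\beta$ projected to $C$ by $\beta$. This system is functional, and all its tests hold. The next lemma is the usual scheme of the partite construction \cite{NR89}.

\begin{lemma}\label{l:partite}
Let $C$ be a Ramsey system, and let $\mathcal K$ be a class of systems over $C$ containing $P_C$. Suppose that for every $P\in\mathcal K$ and every $A$-copy $\alpha$ of $C$ there is $Q\in\mathcal K$ with $Q\to(P)^{\{\alpha\}}$. Then $\mathcal K$ contains a Ramsey system.
\end{lemma}

\begin{proof}
By \eqref{trans} there is $Q\in\mathcal K$ with $Q\to(P_C)^{\mathcal A}$, where $\mathcal A$ consists of all $A$-copies of $C$. Let $c$ be an $r$-coloring of the $A$-copies of $Q$, and let $g\colon P_C\to Q$ be the corresponding morphism. Then $\pi\circ\sigma\mapsto c(g\circ\sigma)$ is a well-defined coloring of $\mathcal A$, and it is constant on some $\beta\circ E$. The restriction of $g$ to the summand of $\beta$ is the required $B$-copy of $Q$.
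\end{proof}

Now fix a system $P$ over $C$ and an $A$-copy $\alpha$ of $C$. Let $\Sigma$ be the set of $A$-copies $\sigma$ of $P$ with $\pi\circ\sigma=\alpha$. For each $\sigma\in\Sigma$ take a new copy $C_\sigma$ of the system $C$, and glue it to $P$ by identifying $\alpha(a)$ with $\sigma(a)$ for all $a\in A$. Since $\alpha$ and $\sigma$ are order embeddings, repeated use of (F3) gives a poset
\[
S=P\cup\bigcup_{\sigma\in\Sigma}C_\sigma ,
\]
which we call the \emph{star}. Its \emph{pieces} are the \emph{core} $P$ and the \emph{petals} $C_\sigma$; each of them is a subposet. The $B$-copies of $S$ are those of its pieces. The projection of $P$ and the identifications of the petals with $C$ combine to a strictly increasing map $\pi\colon S\to C$. By construction,
\begin{equation}\label{overlap}
\text{a point that lies in two different pieces is mapped by $\pi$ into $\alpha(A)$.}
\end{equation}

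We view the pieces as the vertices of a tree, in which the core is adjacent to each petal. Suppose that $X$ is a piece and $z\in S\setminus X$. Let $X'$ be the neighbor of $X$ on the way to a nearest piece containing $z$. One of $X,X'$ is the core and the other is a petal $C_\sigma$, and $\sigma$ is an $A$-copy of both. We call $(X',\sigma)$ the \emph{exit from $X$ towards $z$}. Applying (F3) to $C_\sigma$ and the union of the other pieces, we obtain:
\begin{equation}\label{gate}
\text{if $x\in X$ is comparable with $z$, then some point of $\sigma(A)$ lies weakly between them.}
\end{equation}

The following argument is the one behind J\'onsson's amalgamation theorem \cite{Jo}.

\begin{lemma}\label{l:star}
The star $S$ is a system over $C$.
\end{lemma}

\begin{proof}
Let $\beta$ be a $B$-copy of a piece $X$, and let $z\ge\beta(b),\beta(b')$. We prove that $z\ge\beta(b\vee b')$ by induction on the distance from $X$ to a nearest piece containing $z$. This is clear if $z\in X$. Otherwise let $(X',\sigma)$ be the exit towards $z$. By \eqref{gate} there are $a,a'\in A$ with $\beta(b)\le\sigma(a)\le z$ and $\beta(b')\le\sigma(a')\le z$. The inductive hypothesis for $X'$ gives $\sigma(a\vee a')\le z$, and $\beta(b\vee b')\le\sigma(a\vee a')$ because $X$ is a system.
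\end{proof}

Let $\rho_*\colon P\to S$ be the inclusion of the core. For $\sigma\in\Sigma$, let $\rho_\sigma\colon P\to S$ be $\pi$ followed by the identification of $C$ with $C_\sigma$. These are morphisms over $C$, and
\begin{equation}\label{letters}
\rho_*\circ\tau=\tau\quad\text{and}\quad\rho_\sigma\circ\tau=\sigma\qquad\text{for all }\sigma,\tau\in\Sigma.
\end{equation}
A \emph{variable word} is a word $w\in(\Sigma\cup\{*\})^N$ in which $*$ occurs. Let $w[\tau]\in\Sigma^N$ be the result of substituting $\tau$ for $*$. By the Hales--Jewett theorem \cite{HJ}, which is a consequence of Theorem \ref{DRT}, we can fix $N\ge1$ such that every $r$-coloring of $\Sigma^N$ is constant on $\{w[\tau]:\tau\in\Sigma\}$ for some variable word $w$. (If $\Sigma=\emptyset$, take $N=1$.) Define
\[
\iota_w=(\rho_{w_1},\dots,\rho_{w_N})\colon P\to S^N,\qquad T=T(P,\alpha)=\bigcup_w\iota_w(P),
\]
where $w$ ranges over the variable words. We give $T$ the order induced by the product order of $S^N$. Its $B$-copies are the maps $\iota_w\circ\beta$, where $\beta$ is a $B$-copy of $P$. All coordinates $x_j$ of a point $x\in T$ have the same projection to $C$, and we call it $\pi(x)$.

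\begin{lemma}\label{l:power}
With this notation, the following hold.
\begin{enumerate}[1)]
\item $T$ is a system over $C$. The maps $\iota_w\colon P\to T$ and the coordinate maps $T\to S$ are morphisms over $C$, and each $\iota_w$ is injective.
\item The $A$-copies of $T$ that project to $\alpha$ are exactly the maps $a\mapsto(\sigma_1(a),\dots,\sigma_N(a))$ with $\sigma_1,\dots,\sigma_N\in\Sigma$. Every $r$-coloring of them is constant on $\iota_w\circ\Sigma$ for some $w$. In particular, $T\to(P)^{\{\alpha\}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
1): The map $\iota_w$ is injective because $*$ occurs in $w$, and it is increasing in each coordinate. Every coordinate of a $B$-copy of $T$ is a $B$-copy of $S$, so joins are sent to suprema by Lemma \ref{l:star}. If $x<y$ in $T$, then $x_j<y_j$ for some $j$. Hence $\pi(x)<\pi(y)$, and therefore $x_j<y_j$ for all $j$.

2): By \eqref{letters}, the sequence of coordinates of $\iota_w\circ\tau$ is $w[\tau]$ for every $\tau\in\Sigma$. Every word in $\Sigma^N$ has this form. The rest follows from the choice of $N$.
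\end{proof}

\subsection{Functional systems}\label{ss:functional}

An $A$-copy $\alpha$ of a system is \emph{closed} if every meet triple of the form $(\alpha(a),\alpha(a'),m)$ satisfies $m=\alpha(a\wedge a')$. In a functional system all $A$-copies are closed.

\begin{lemma}\label{l:closed}
Let $P$ be a functional system over $C$, let $\alpha$ be an $A$-copy of $C$, and let $T=T(P,\alpha)$.
\begin{enumerate}[1)]
\item Every $A$-copy of $T$ that projects to $\alpha$ is closed in $T$.
\item If $\alpha$ is closed in $C$, then $T$ is functional.
\end{enumerate}
\end{lemma}

\begin{proof}
1): Let $\sigma=(\sigma_1,\dots,\sigma_N)$ be such a copy. Let $(x,y,m)$ be a meet triple of $P$ with $\iota_w(x)=\sigma(a)$ and $\iota_w(y)=\sigma(a')$. We check in each coordinate that $\iota_w(m)=\sigma(a\wedge a')$. If $w_j=*$, then $x=\sigma_j(a)$ and $y=\sigma_j(a')$, so $m=\sigma_j(a\wedge a')$ by functionality. Since such a $j$ exists, the points $x,y,m$ project to $\alpha(a),\alpha(a'),\alpha(a\wedge a')$. If $w_j=\tau\in\Sigma$, it follows that $\tau(a)=\sigma_j(a)$ and $\tau(a')=\sigma_j(a')$. By functionality again, $\rho_\tau(m)=\tau(a\wedge a')=\sigma_j(a\wedge a')$.

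2): Let $(x,y,m)$ and $(x,y,m')$ be meet triples of $T$. They are images of meet triples of $P$ under some $\iota_w$ and $\iota_{w'}$. If $w=w'$, then $m=m'$, because $\iota_w$ is injective and $P$ is functional. Otherwise choose $i$ with $w_i\ne w'_i$. Both $x_i$ and $y_i$ lie in two different pieces, so by \eqref{overlap} we can write $\pi(x)=\alpha(a)$ and $\pi(y)=\alpha(a')$. As $\alpha$ is closed, $\pi(m)=\pi(m')=\alpha(a\wedge a')$.

It follows that $(x_j,y_j,m_j)$ is a meet triple of the core for every $j$. Indeed, this is clear if $w_j=*$, and if $w_j=\tau\in\Sigma$ the triple is $(\tau(a),\tau(a'),\tau(a\wedge a'))$. The same applies to $(x_j,y_j,m'_j)$. Hence $m_j=m'_j$ for all $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:functional}]
Let $C$ be a Ramsey system. We verify the hypothesis of Lemma \ref{l:partite} for the class of functional systems over $C$. Fix such a system $P$ and an $A$-copy $\alpha$ of $C$. Let $T=T(P,\alpha)$, and let $\mathcal A$ be the set of $A$-copies of $T$ that project to $\alpha$. They are closed in $T$ by part 1) of Lemma \ref{l:closed}.

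Let $\widetilde P$ be the disjoint union of copies of $P$, one for each variable word $w$. We make it a system over $T$ by using $\iota_w$ on the summand of $w$. It is functional. Starting from $\widetilde P$, perform the construction of Subsection \ref{ss:stars} once for each member of $\mathcal A$, with $T$ in the role of $C$. By part 2) of Lemma \ref{l:closed}, Lemma \ref{l:power} and \eqref{trans}, the result is a functional system $Q$ over $T$ with $Q\to(\widetilde P)^{\mathcal A}$.

Let $c$ be an $r$-coloring of the $A$-copies of $Q$, and let $g\colon\widetilde P\to Q$ be the corresponding morphism. Write $g_w$ for its restriction to the summand of $w$.  Then $\iota_w\circ\sigma\mapsto c(g_w\circ\sigma)$, for $\sigma\in\Sigma$, is a well-defined coloring of $\mathcal A$. By Lemma \ref{l:power} it is constant on some $\iota_w\circ\Sigma$, so $c$ is constant on $g_w\circ\Sigma$. When $Q$ is regarded as a system over $C$, the map $g_w$ is a morphism over $C$. Hence $Q\to(P)^{\{\alpha\}}$.
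\end{proof}

\subsection{Correcting the meets}\label{ss:meets}

A \emph{height function} on a system $C$ is a strictly increasing map $\lambda\colon C\to\{0,\dots,h\}$. Every system over $C$ inherits the height function $\lambda\circ\pi$, with the same $h$, and we denote it by $\lambda$ as well. The \emph{weight} of a test $(x,y,m,z)$ is
\[
\lambda(x)+\lambda(y)-2\lambda(z)\in\{0,\dots,2h\}.
\]
Morphisms over $C$ preserve weights. A system is \emph{$k$-correct} if all its tests of weight at most $k$ hold. The next lemma is the main step of the proof. Observe that it assumes less about $C$ than it concludes about $T$.

\begin{lemma}\label{l:key}
Let $C$ be a functional $k$-correct system, let $P$ be a functional $(k+1)$-correct system over $C$, and let $\alpha$ be an $A$-copy of $C$. Then $T=T(P,\alpha)$ is functional and $(k+1)$-correct.
\end{lemma}

\begin{proof}
Functionality follows from Lemma \ref{l:closed}. We start by locating the failures in the star.

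\begin{claim}\label{c:piece}
A failing test of $S$ whose weight is least among all failing tests of $S$ is a test of a single piece.
\end{claim}

\begin{proof}[Proof of Claim]
Let $(x,y,m,z)$ be such a test. Among the pieces that have $(x,y,m)$ as a meet triple, choose $X$ as close as possible to a piece containing $z$. Suppose that $z\notin X$, and let $(X',\sigma)$ be the exit towards $z$. By \eqref{gate} there are $a,a'\in A$ with
\[
z\le\sigma(a)\le x\quad\text{and}\quad z\le\sigma(a')\le y .
\]
Put $u=\sigma(a\wedge a')$. Then $(\sigma(a),\sigma(a'),u)$ is a meet triple of both $X$ and $X'$. If $\sigma(a)=x$ and $\sigma(a')=y$, then $u=m$ because $X$ is functional, and $X'$ contradicts the choice of $X$.

So the test $(\sigma(a),\sigma(a'),u,z)$ has smaller weight than $(x,y,m,z)$, and it holds: $z\le u$. Since $u\in X$ and $z\notin X$, in fact $z<u$. Then $(x,y,m,u)$ is also a test of smaller weight, and it holds: $u\le m$. We obtain $z\le m$, a contradiction.
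\end{proof}

All pieces are $k$-correct, so $S$ is $k$-correct by the claim. The core is $(k+1)$-correct, so a second use of the claim shows that
\begin{equation}\label{petal}
\text{every failing test of $S$ of weight at most $k+1$ is a test of a petal.}
\end{equation}

Suppose that $t=(x,y,m,z)$ is a failing test of $T$ of weight at most $k+1$. Its coordinates $t_j=(x_j,y_j,m_j,z_j)$ are tests of $S$ of the same weight. Since $T$ has the product order, some $t_j$ fails. By \eqref{petal} this $t_j$ is a test of a petal, and $\pi$ maps each petal isomorphically onto $C$. Hence the test $\pi(t)$ fails in $C$. Every $t_j$ projects to $\pi(t)$, so \emph{every} $t_j$ fails, and by \eqref{petal} every $t_j$ lies in a petal.

There are variable words $w$ and $w'$ with $x,y,m\in\iota_w(P)$ and $z\in\iota_{w'}(P)$. Choose $j$ with $w_j=*$. Then $x_j$ and $y_j$ lie in the core as well as in a petal, so $\pi(x),\pi(y)\in\alpha(A)$ by \eqref{overlap}. A coordinate with $w'_j=*$ shows in the same way that $\pi(z)\in\alpha(A)$. Write $\pi(x)=\alpha(a)$, $\pi(y)=\alpha(a')$ and $\pi(z)=\alpha(a'')$. As $C$ is functional, $\pi(m)=\alpha(a\wedge a')$. As $\alpha$ is an order embedding, $a''\le a\wedge a'$. So $\pi(t)$ holds, a contradiction.
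\end{proof}

\begin{proof}[Proof of Proposition \ref{p:meets}]
Let $C^{(0)}$ be a functional Ramsey system, and fix a height function $\lambda\colon C^{(0)}\to\{0,\dots,h\}$. A test of weight $0$ has $x=y=z$, and then $m=x$ because $B$-copies are injective. Thus $C^{(0)}$ is $0$-correct.

Suppose that $C^{(k)}$ is a functional $k$-correct Ramsey system over $C^{(0)}$. By Lemmas \ref{l:power} and \ref{l:key}, the class of functional $(k+1)$-correct systems over $C^{(k)}$ satisfies the hypothesis of Lemma \ref{l:partite}. So it contains a Ramsey system $C^{(k+1)}$. No test has weight greater than $2h$, and therefore all tests hold in $C^{(2h)}$.
\end{proof}

The proof of Theorem \ref{main} is now complete.

\begin{remark}
Theorem \ref{main} also holds for embeddings that preserve $0$ and $1$. Let $L$ be as in the theorem, and suppose that each interval $[u,v]$ of $L$ has an $r$-coloring $c_{u,v}$ witnessing that it is not a solution of the bounded problem. Color $\alpha\in\Emb(A,L)$ by $c_{\alpha(0),\alpha(1)}(\alpha)$. A monochromatic $\beta\circ\Emb(A,B)$ contradicts the choice of $c_{\beta(0),\beta(1)}$.
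\end{remark}

\subsection{Ramsey degrees and the universal minimal flow of $\Aut(\LL)$}\label{ss:umf}

We need the following results from \cite[Sections 4, 7 and 10]{KPT}. Let $\mathcal C^*$ be a Fra\"{\i}ss\'e class of linearly ordered finite structures, and let $\mathcal C$ be the class of their reducts without the order. The orders that occur in $\mathcal C^*$ are called \emph{admissible}. Assume that admissible orders extend along embeddings in $\mathcal C$. If $\mathcal C^*$ has the Ramsey property, then the automorphism group of its limit is extremely amenable. Suppose that it also has the \emph{ordering property}: for each $A\in\mathcal C$ there is $L\in\mathcal C$ such that every admissible ordering of $A$ embeds into every admissible ordering of $L$. Then:
\begin{itemize}
\item the Ramsey degree of $A\in\mathcal C$ is the number of admissible orders on $A$ divided by $|\Aut(A)|$;
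\item the universal minimal flow of the automorphism group of the limit of $\mathcal C$ is the space of linear orders on that limit which are admissible on each finite substructure.
\end{itemize}

Ordered lattices form a Fra\"{\i}ss\'e class. The class is hereditary, and ordinal sums give joint embeddings. Amalgamation follows from these properties and Theorem \ref{main}, as it does for every Ramsey class of rigid structures (see \cite[Section 3]{KPT}). Admissible orders extend by (F2).

\begin{proposition}\label{p:op}
The class of ordered lattices has the ordering property.
\end{proposition}

\begin{proof}
By taking ordinal sums, it suffices to treat one ordered lattice $A$ at a time. Let $N_5$ be the pentagon, with $0<x<y<1$ and with $z$ incomparable to $x$ and $y$. Order it so that $x\prec z\prec y$, and let $B$ be the ordinal sum of $A$ and $N_5$. Let $D$ be the ordered four-element Boolean lattice. Take $(L,\preceq)$ from Theorem \ref{main} for $D$, $B$ and two colors.

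Let $\preceq'$ be any linear extension of $L$. Color an element of $\Emb(D,L)$ according to whether $\preceq$ and $\preceq'$ agree on the images of the two atoms. Any two incomparable elements generate a copy of $D$. Hence there is a copy of $B$ in $(L,\preceq)$ on which the two orders either agree on all incomparable pairs or disagree on all of them. The second case gives $y\prec' z\prec' x$, which contradicts $x<y$. So the two orders coincide on this copy of $B$, and $A$ embeds into $(L,\preceq')$.
\end{proof}

\begin{corollary}
The Ramsey degree of a finite lattice $A$ in the class of finite lattices is the number of linear extensions of $A$ divided by $|\Aut(A)|$. It equals one if and only if $A$ is an ordinal sum of antichains.
\end{corollary}

\begin{proof}
Only the last assertion remains to be proved. The degree is one exactly when $\Aut(A)$ acts transitively on the linear extensions, and this is clearly so for an ordinal sum of antichains. Conversely, assume transitivity, and let $x,y$ be incomparable. Take a linear extension that lists first the elements strictly below $x$ or $y$, then $x$ and $y$, and then the rest. Exchanging $x$ and $y$ gives another linear extension, so the transposition of $x$ and $y$ is an automorphism. Thus incomparable elements have the same strict upper bounds and the same strict lower bounds. It follows that being equal or incomparable is an equivalence relation, and that $A$ is the ordinal sum of its classes.
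\end{proof}

The KPT correspondence, together with Theorem \ref{main} and Proposition \ref{p:op}, also yields the following.

\begin{theorem}
The automorphism group of the Fra\"{\i}ss\'e limit of the ordered lattices is extremely amenable. The universal minimal flow of $\Aut(\LL)$ is its action on the compact metrizable space of all linear extensions of the lattice order of $\LL$.\qed
\end{theorem}

\section{The Ramsey property of $p$-Banach spaces}\label{sec:p}

For $p<1$ the dual of an isometric embedding need not be a quotient map, so we cannot hope to approximate it by a rigid surjection. We keep the perturbation step of \cite{BLLM}, but use it to make the ranges of the embeddings linearly independent. What remains is a problem about colorings of vertices. As in \cite{NR76}, it is solved by a hypergraph of large girth and large chromatic number.

\subsection{$p$-normed spaces and the $p$-Gurarij space}

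Fix $0<p\le1$. The scalars may be real or complex. A \emph{$p$-norm} satisfies the axioms of a norm, with the triangle inequality replaced by $\nrm{x+y}^p\le\nrm{x}^p+\nrm{y}^p$. Finite-dimensional $p$-normed spaces are closed under quotients, finite $\ell_p$-sums and finite $\ell_\infty$-sums. In this section $\Emb(X,Y)$ is the set of linear isometric embeddings. The distance between two operators is $d(U,V)=\nrm{U-V}^p$.

The $p$-Gurarij space $\GG_p$ is the unique separable $p$-Banach space of almost universal disposition \cite{CGK}. We use two of its properties, both proved there. It contains an isometric copy of every finite-dimensional $p$-normed space. Moreover, for each finite-dimensional $X\subseteq\GG_p$, the restrictions of the surjective linear isometries of $\GG_p$ are dense in $\Emb(X,\GG_p)$. The group $\Iso(\GG_p)$ of these isometries carries the topology of pointwise convergence.

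The following correction lemma is known \cite{KuS,CGK}. We recall the proof.

\begin{lemma}\label{l:correct}
Let $\eta>0$, and let $U\colon X\to Z$ be a linear map between finite-dimensional $p$-normed spaces such that $(1-\eta)\nrm{x}^p\le\nrm{Ux}^p\le\nrm{x}^p$ for all $x$. Then there are a finite-dimensional $p$-normed space $Z'$ containing $Z$ isometrically, and $\bar U\in\Emb(X,Z')$ with $d(U,\bar U)\le\eta$.
\end{lemma}

\begin{proof}
On $Z'=X\oplus Z$ consider the quotient $p$-norm given by
\[
\nrm{(x,z)}^p=\inf_{u\in X}\bigl(\nrm{x-u}^p+\nrm{z+Uu}^p+\eta\nrm{u}^p\bigr).
\]
The upper bound on $U$ shows that $z\mapsto(0,z)$ is isometric, and the lower bound shows that $\bar Ux=(x,0)$ is isometric. The choice $u=x$ gives $\nrm{(x,-Ux)}^p\le\eta\nrm{x}^p$.
\end{proof}

\subsection{The approximate Ramsey property and the group $\Iso(\GG_p)$}

\begin{theorem}\label{t:arp}
For all finite-dimensional $p$-normed spaces $X,Y$, every $r\in\N$ and every $0<\vep<1$ there is a finite-dimensional $p$-normed space $Z$ with the following property. For every $r$-coloring of $\Emb(X,Z)$ there are $\gamma\in\Emb(Y,Z)$ and a color such that each element of $\gamma\circ\Emb(X,Y)$ is within distance $\vep$ of an embedding of that color.
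\end{theorem}

\begin{proof}
We may assume that $X\ne0$ and $\Emb(X,Y)\neq\emptyset$. Put $\eta=\vep/4$, and let $E$ be a finite $\eta$-dense subset of $\Emb(X,Y)$ with at least two elements. Let $Y'$ be the $\ell_\infty$-sum of $Y$ and of copies of $X$ indexed by $E$, and let $J\colon Y\to Y'$ be the inclusion. For $e\in E$, let $e'(x)\in Y'$ have the entry $e(x)$ in $Y$, the entry $\eta^{1/p}x$ in the copy indexed by $e$, and zeros elsewhere. Then $e'\in\Emb(X,Y')$ and $d(e',J\circ e)=\eta$. With $K=|E|/\eta$ we have
\begin{equation}\label{indep}
\sum_{e\in E}\nrm{x_e}^p\le K\Bigl\|\sum_{e\in E}e'(x_e)\Bigr\|^p\qquad\text{for all }(x_e)\in X^E.
\end{equation}

Fix an integer $R\ge2K/\eta$. By a theorem of Erd\H{o}s and Hajnal \cite{EH}, there is a finite $|E|$-uniform hypergraph of chromatic number greater than $r$ whose bipartite incidence graph $\Gamma$ has no cycle of length at most $2R$. We may assume that each vertex lies in a hyperedge. For each hyperedge $H$ choose a bijection $v\mapsto e_{H,v}$ from $H$ onto $E$. Form the $\ell_p$-sum of a copy of $Y'$ for each hyperedge and a copy of $X$ for each vertex. Let $Z_0$ be its quotient in which, for $v\in H$ and $x\in X$, the vector $e'_{H,v}(x)$ at $H$ is identified with the vector $x$ at $v$. We obtain contractions $\beta_H\colon Y'\to Z_0$ and $\alpha_v\colon X\to Z_0$ with $\beta_H\circ e'_{H,v}=\alpha_v$.

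\begin{claim}
For every hyperedge $H_0$ and every $y\in Y'$ of norm one, $\nrm{\beta_{H_0}(y)}^p\ge1-\eta$.
\end{claim}

\begin{proof}[Proof of Claim]
A representative of $\beta_{H_0}(y)$ is given by vectors $x_{H,v}\in X$, one for each edge of $\Gamma$. Its entries are
\[
z_H=y_H-\sum_{v\in H}e'_{H,v}(x_{H,v}),\qquad z_v=\sum_{H\ni v}x_{H,v},
\]
where $y_{H_0}=y$ and $y_H=0$ for $H\neq H_0$. Let $s$ be the sum of the $p$-th powers of the norms of these entries. We must show that $s\ge1-\eta$, so assume that $s\le1$. By \eqref{indep},
\[
\sum_{H}\sum_{v\in H}\nrm{x_{H,v}}^p\le K(s+1)\le2K.
\]
Let $s_i$ be the contribution to $s$ of the nodes of $\Gamma$ at distance $i$ from $H_0$. Let $m_i$ be the sum of $\nrm{x_{H,v}}^p$ over the edges of $\Gamma$ that join a node at distance $i-1$ to a node at distance $i$. Then $m_k\le2K/R\le\eta$ for some $1\le k\le R$.

The maps $e'_{H,v}$ are isometric, so the $p$-triangle inequality at $H_0$ gives $1\le s_0+m_1$. Let $1\le i<R$. A node at distance $i$ has exactly one neighbor at distance $i-1$, and its other neighbors are at distance $i+1$. Summing the $p$-triangle inequalities at these nodes gives $m_i\le s_i+m_{i+1}$. Hence $1\le s_0+\dots+s_{k-1}+m_k\le s+\eta$.
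\end{proof}

By the claim, Lemma \ref{l:correct} applies to every $\beta_H$ and every $\alpha_v$. Using it finitely many times, we find $Z\supseteq Z_0$ and isometric embeddings $\bar\beta_H$ and $\bar\alpha_v$ into $Z$ that are within $\eta$ of $\beta_H$ and $\alpha_v$, respectively.

Given an $r$-coloring of $\Emb(X,Z)$, give each vertex $v$ the color of $\bar\alpha_v$. Choose a monochromatic hyperedge $H$, and put $\gamma=\bar\beta_H\circ J$. For $U\in\Emb(X,Y)$ pick $v\in H$ such that $e=e_{H,v}$ is within $\eta$ of $U$. Consecutive terms of the list
\[
\gamma\circ U,\quad\bar\beta_H\circ J\circ e,\quad\bar\beta_H\circ e',\quad\beta_H\circ e'=\alpha_v,\quad\bar\alpha_v
\]
are at distance at most $\eta$. Therefore $d(\gamma\circ U,\bar\alpha_v)\le\vep$.
\end{proof}

We finish with the standard KPT argument \cite{MT,BLLM}.

\begin{theorem}
The group $G=\Iso(\GG_p)$ is extremely amenable for every $0<p\le1$.
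\end{theorem}

\begin{proof}
Let $c\colon G\to[0,1]$ be left uniformly continuous, let $F\subseteq G$ be finite, and let $r\ge1$ be an integer. By \cite[Theorem 2.1.11]{Pe}, it suffices to find $g\in G$ such that $c$ has oscillation at most $3/r$ on $gF$. Choose a finite-dimensional $X\subseteq\GG_p$ and $0<\vep<1$ such that $d(g|_X,g'|_X)\le3\vep$ implies $|c(g)-c(g')|\le1/r$. Let $Y$ be the span of the spaces $f(X)$ for $f\in F$. Take $Z$ from Theorem \ref{t:arp}, and realize it as a subspace of $\GG_p$.

For each $U\in\Emb(X,Z)$ choose $g_U\in G$ with $d(g_U|_X,U)\le\vep$. Divide $[0,1]$ into $r$ intervals of length $1/r$, and color $U$ by the interval containing $c(g_U)$. Theorem \ref{t:arp} gives an embedding $\gamma$ and an interval $I$. Choose $g\in G$ with $d(g|_Y,\gamma)\le\vep$. For each $f\in F$ there is $U$ of color $I$ within $\vep$ of $\gamma\circ f|_X$, and then $d(gf|_X,g_U|_X)\le3\vep$. So $c(gf)$ is within $1/r$ of $I$ for every $f\in F$.
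\end{proof}

\end{document}
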